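\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\JJ}{\mathbb J}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fr}{\mathfrak}
\newcommand{\cl}{\mathcal}
\newcommand{\sm}{\mathsf m}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\e}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
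\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Stationary measures on homogeneous bundles]{Stationary measures on homogeneous bundles and random walks on $k$-lattices in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stationary measures of compactly supported Zariski dense random walks of a semisimple group on bundles over its flag varieties whose fibers are finite-volume homogeneous spaces. The group may have any rank, and the action on the fiber need not be expanding. Every ergodic stationary measure is a component of an explicit measure built from a homomorphism of the acting group and a commuting diagonal flow.

As an application, for $\SL_n(\R)$, $\Sp_n(\R)$ and $\SO(p,q)$ with $p>q$, apart from two groups of low dimension, the walk on $k$-lattices in $\R^n$ equidistributes from every starting point. In particular, every orbit of a Zariski dense subgroup contains a dense set of shapes.
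\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The homothety classes of rank-$k$ discrete subgroups of $\R^n$ form a bundle over the Grassmannian with fiber $\PGL_k(\R)/\PGL_k(\Z)$. Random walks on the base and on the fiber are each well understood. On the base there is Furstenberg's boundary theory, see \cite{BQbook,BQproj}. On the fiber there is the theorem of Benoist and Quint \cite{BQ2}, by which ergodic stationary measures are invariant and homogeneous. Neither theory applies to the total space, where the fiber is moved by a cocycle over the base.

Sargent and Shapira \cite{SS} began the study of such walks with $2$-lattices in $\R^3$. They proved that a Zariski dense walk in $\SL_3(\R)$ has a unique stationary measure, and they found exceptional stationary measures for $\SO(2,1)$. They named $k$-lattices in $\R^n$, and general homogeneous bundles, as the next cases to treat. Gorodnik, Li and Sert \cite{GLS} considered general bundles when the acting group is locally isomorphic to $\SL_2(\R)$. They settled all configurations but one, and singled out general acting groups as the remaining challenge.

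More is known for orbits of a \emph{lattice} of the acting group, because the theory of unipotent flows is then available. Norm ball averages were determined by Bersudsky and Xing \cite{BX} for $\SL_n(\R)$ acting on $(n-1)$-lattices, by Bersudsky and Shah \cite{BS} for $\SO(n,1)$, and by Bersudsky, Kim and Lim \cite{BKL} for the irreducible representations of $\SL_2(\R)$. The paper \cite{BS} proves the conjecture of \cite{SS} on the density of shapes, and reports an earlier unpublished proof by Bader and Shapira. These methods do not reach subgroups of infinite covolume.

In this paper we solve the classification problem for compactly supported walks, for every semisimple group without compact factors and every position of that group relative to the bundle.

\subsection*{Concrete definitions and results}
Let $H$ be the group of real points of a simply connected semisimple algebraic group without compact factors. Every connected linear semisimple Lie group without compact factors is a finite quotient of such an $H$, and walks lift to $H$. Fix an Iwasawa decomposition $H=KAU$, and put
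\[
M:=Z_K(A),\qquad P:=MAU,\qquad B:=AU.
\]
Throughout, $\mu$ is a compactly supported probability measure on $H$ whose support generates a Zariski dense semigroup $\Gamma$.

Let $S$ be a closed subgroup of some $\GL_N(\R)$, let $\Delta\subseteq S$ be a lattice, and put $Y:=S/\Delta$. Let $\rho:B\to S$ be a continuous homomorphism such that $\Ad\rho(A)$ is diagonalizable over $\R$. Our space is
\[
X:=(H\times Y)/\!\sim,\qquad (h,y)\sim(h\beta^{-1},\rho(\beta)y)\quad(\beta\in B),
\]
with $H$ acting on the left of the first coordinate. The map $(k,y)\mapsto[k,y]$ identifies $K\times Y$ with $X$. The \emph{fiber measures} of a probability measure on $X$ are its conditional measures on the sets $\{k\}\times Y$, viewed as measures on $Y$. A probability measure $\nu$ is \emph{stationary} if $\mu*\nu=\nu$.

Suppose that $\rho$ extends to a closed subgroup $Q\supseteq B$, for instance a parabolic subgroup. Then $X$ maps properly and equivariantly onto the corresponding bundle over $H/Q$, and every ergodic stationary measure on that bundle is the image of one on $X$. So it suffices to treat $X$. This also covers the space of $k$-lattices in any representation of $H$, since an ergodic stationary measure on a Grassmannian lives on the orbit of a $B$-invariant subspace \cite{BQproj}.

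Let $\bar\nu$ be the right $M$-invariant lift to $K\cong H/B$ of the unique stationary measure on $H/P$.

\begin{definition}\label{def:standard}
Suppose we are given:
\begin{enumerate}
\item a closed connected subgroup $L\subseteq S$ normalized by $\rho(B)$;
\item homomorphisms $\phi:H\to N_S(L)$ and $\chi:A\to N_S(L)/L$ whose images commute modulo $L$, and such that $\rho(au)=\chi(a)\phi(au)$ modulo $L$ for $a\in A$, $u\in U$;
\item a probability measure $\sm$ on $Y$ which is invariant under $L$, $\chi(A)$ and $\phi(\Gamma)$.
\end{enumerate}
The associated \emph{standard measure} on $X\cong K\times Y$ is
\[
\nu_{L,\phi,\sm}:=\int_K\delta_k\otimes\phi(k)^{-1}\sm\;d\bar\nu(k).
\]
\end{definition}

\begin{theorem}\label{thm:main}
Standard measures are stationary. Conversely, let $\nu$ be an ergodic stationary probability measure on $X$. Then there are $L,\phi,\chi,\sm$ as above such that
\[
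\nu\le[M:M^\circ]\,\nu_{L,\phi,\sm},
\]
and the fiber measures of $\nu$ are invariant under $L$ and $\chi(A)$. In particular, the ergodic stationary measures are exactly the ergodic components of the standard measures.
\end{theorem}

Each ingredient is needed. The homomorphism $\phi$ accounts for the exceptional measures of \cite{SS}, and $\chi$ for the measures invariant under a diagonal flow in \cite{GLS}. For most bundles $\phi$ has to be trivial.

\begin{corollary}\label{cor:stiff}
Suppose that each simple ideal of $\operatorname{Lie}(H)$ either meets $\ker d\rho\cap\operatorname{Lie}(U)$ nontrivially or does not embed in $\operatorname{Lie}(S)$. Then the fiber measures of every stationary measure on $X$ are $\rho(B)$-invariant.
\end{corollary}
\begin{proof}
We may assume that the measure is ergodic. Under either condition, $\phi$ is trivial modulo $L$ on the corresponding simple factor. So $\rho(U)\subseteq L$, and $\rho=\chi$ on $A$ modulo $L$.
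\end{proof}

\subsection*{Orbits of $k$-lattices}
Let $X_{k,n}$ be the space of homothety classes of $k$-lattices in $\R^n$. The \emph{natural lift} of a measure on $\Gr_k(\R^n)$ is obtained by putting the $\PGL_k(\R)$-invariant probability measure on each fiber.

\begin{theorem}\label{thm:lattices}
Let $2\le k\le n-1$. Let $H$ be $\SL_n(\R)$, or $\Sp_n(\R)$ with $n$ even, or $\SO(p,q)^\circ$ with $p+q=n$, $p>q\ge1$ and $(p,q)\ne(2,1),(3,2)$. Let $\mu$ be a compactly supported Zariski dense probability measure on $H$. Then:
\begin{enumerate}
\item There is a unique stationary probability measure $\nu$ on $X_{k,n}$. It is the natural lift of the unique stationary measure on $\Gr_k(\R^n)$.
\item For every $k$-lattice $\Lambda$ and $\mu^{\otimes\mathbb N}$-almost every $(g_1,g_2,\dots)$,
\[
\lim_{N\to\infty}\frac1N\sum_{j=1}^Nf([g_j\cdots g_1\Lambda])=\nu(f),\qquad\forall f\in C_c(X_{k,n}).
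\]
\end{enumerate}
If $H=\SL_n(\R)$ or $H=\SO(n-1,1)^\circ$, the same holds on the space of orthogonal pairs $([\Lambda_1],[\Lambda_2])$ of ranks $k$ and $n-k$, with $g$ acting on $\Lambda_2$ by its inverse transpose and with the product measure on the fibers.
\end{theorem}

The case $n=3$ is \cite{SS}. The last assertion concerns the space studied in \cite{BS}. We obtain the density of shapes for thin groups in all these dimensions.

\begin{corollary}
Let $\Gamma$ be a Zariski dense subsemigroup of a conjugate of one of the groups in Theorem~\ref{thm:lattices}. For every $k$-lattice $\Lambda$, the shapes of the lattices $\gamma\Lambda$, $\gamma\in\Gamma$, are dense in $\mathrm{PO}(k)\backslash\PGL_k(\R)/\PGL_k(\Z)$. If $\Gamma\subseteq\SL_n(\Z)$ and $0\neq v_0\in\Z^n$, the shapes of the lattices $v^\perp\cap\Z^n$, $v\in\Gamma v_0$, are dense.
\end{corollary}
\begin{proof}
Choose a finitely supported Zariski dense $\mu$ on $\Gamma$. By Theorem~\ref{thm:lattices}, the closure of $\Gamma[\Lambda]$ contains $\supp\nu$, hence a whole fiber. For the second claim, apply the first to the inverse transpose of $\Gamma$.
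\end{proof}

\begin{remark}
We do not treat measures of unbounded support. For a general bundle we classify the stationary measures but make no claim about individual trajectories.
\end{remark}

\subsection*{The method}
We take two points which approach each other under a common sequence of random matrices, and insert one extra random word into that sequence. Either the two points then drift apart, which produces unipotent invariance and lets us pass to a smaller fiber, or they do not, and then $\rho|_U$ extends to $H$.

The exponential drift is due to Benoist and Quint \cite{BQ2}. Our four points and our choice of times follow the variant of Eskin and Mirzakhani \cite{EMi} and Eskin and Lindenstrauss \cite{EL}; see \cite{BEFR} for a general smooth version. The use of points in different fibers, and of cross-ratios, appears in \cite{GLS}. Drift into the normalizer of a unipotent group goes back to Ratner \cite{Ra} and Margulis and Tomanov \cite{MT}. The point specific to our argument is that the sequence after the inserted word is left unchanged. This synchronizes all weights of $A$ at once, so we need no local limit theorem and no assumption on the Lyapunov spectrum of the fiber. Ratner's theorem and the theorem of Benoist and Quint are used as inputs.

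\section{Frames and tail measures}\label{sec:frames}

In Sections~\ref{sec:frames}--\ref{sec:reduced} we allow $S$ to be a quotient of a closed linear group by a closed normal subgroup, and we only assume that $\Delta$ is discrete. Lie algebras are denoted by gothic letters. Every homomorphism $\fr h\to\fr s$ integrates to $H$, because it lifts to the linear group by Levi's theorem. We fix an ergodic stationary measure $\nu$ on $X$.

\subsection{Frames}
The group $G:=H\times S$ acts on $H\times Y$ by $(g,s)(h,y)=(hg^{-1},sy)$. This commutes with left multiplication by $H$, which we call \emph{the walk}. Write $\beta^\rho:=(\beta,\rho(\beta))$ for $\beta\in B$, so that $X=B^\rho\backslash(H\times Y)$. Let $\fr g_\theta$, $\theta\in\fr a^*$, be the weight spaces of $A^\rho$. Let $U^-$ be opposite to $U$, and put $P^-:=MAU^-$.

Let $\Omega:=(\supp\mu)^{\mathbb N}$, with the product measure. For a \emph{past} $b=(b_1,b_2,\dots)\in\Omega$, let $\nu_b:=\lim b_1\cdots b_n\nu$ be Furstenberg's limit measure, and put $\hat\nu:=\int\delta_b\otimes\nu_b\,db$. A letter $g\in\supp\mu$ acts on $\Omega\times X$ by $g(b,x)=((g,b_1,b_2,\dots),gx)$, and $\mu*\hat\nu=\hat\nu$. Adding an independent \emph{future} $\omega=(g_0,g_1,\dots)$ gives a probability space $(\cl Z,\PP)$ of triples $q=(\omega,b,x)$. The map
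\[
T(\omega,b,x):=((g_1,g_2,\dots),g_0(b,x))
\]
is invertible, preserves $\PP$, and is ergodic.

We recall some facts from \cite{BQbook}. Almost surely, the image of $x$ in $H/P$ is a function $\xi(b)$ of the past. For any $\eta_0\in H/P^-$, the limit $\eta(\omega):=\lim g_0^{-1}\cdots g_n^{-1}\eta_0$ exists almost surely and does not depend on $\eta_0$. The laws of $\xi$ and $\eta$ give no mass to proper subvarieties; let $\cl L$ and $\cl L^-$ be their supports. Thus $\xi(b)$ and $\eta(\omega)$ are transverse, and $x$ has a unique representative
\[
f(q)=(h(q),y(q))\quad\text{with}\quad h(q)\in KU,\quad h(q)P^-=\eta(\omega).
\]
We call it the \emph{frame} of $q$. We have
\begin{equation}\label{eq:frame}
f(T^nq)=a_n(q)^\rho\,g_{n-1}\cdots g_0\,f(q),\qquad a_n(q)=\exp\sigma_n(q),
\end{equation}
where $\sigma_n(q)=\sigma(g_{n-1}\cdots g_0,\xi(b))\in\fr a$ is the Iwasawa cocycle. It is a Birkhoff sum of a bounded function. We use two more facts from \cite{BQbook}.
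\begin{itemize}
\item[(F1)] Almost surely $\sigma_n/n\to\lambda$, where $\lambda$ is in the open Weyl chamber $\fr a^{++}$. Moreover, $(\sigma_n-n\lambda)/\sqrt n$ converges in law to a nondegenerate Gaussian.
\item[(F2)] For almost every $\omega$ and all $\xi,\xi'$ transverse to $\eta(\omega)$, the difference $\sigma(g_n\cdots g_0,\xi)-\sigma(g_n\cdots g_0,\xi')$ is bounded in $n$.
\end{itemize}
(For (F2), note that in each proximal irreducible representation the limit points of the normalized products have rank one, with kernel determined by $\eta(\omega)$.)

Call $\theta\in\fr a^*$ \emph{tame} if $\theta=0$ or $\theta(\lambda)<0$. Sums of tame weights are tame. By Eagleson's theorem \cite{Ea}, the limit law in (F1) is the same under every probability measure $\PP'\ll\PP$. Hence
\begin{equation}\label{eq:wild}
\liminf_{n\to\infty}\PP'\big(\theta(\sigma_n)\ge n^{1/4}\big)\ge\tfrac12\qquad\text{if $\theta$ is not tame}.
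\end{equation}

Let $\varpi$ be the law of a word $\gamma$ which has length $r\ge1$ with probability $2^{-r}$, and independent letters of law $\mu$. Put $\gamma q:=(\omega,\gamma(b,x))$. The map $(\gamma,q)\mapsto\gamma q$ sends $\varpi\otimes\PP$ to $\PP$. Define $u(\gamma,q)\in U$ by $h(q)^{-1}\gamma h(q)\in P^-u(\gamma,q)$. Then
\begin{equation}\label{eq:insert}
f(\gamma q)\in A^\rho\,u(\gamma,q)^\rho\,\gamma f(q).
\end{equation}
The map $\gamma\mapsto u(\gamma,q)$ is rational and dominant, and $\Gamma$ is Zariski dense. Therefore:
\begin{itemize}
\item[(F3)] For almost every $q$, no nonzero polynomial on $U$ vanishes at $u(\gamma,q)$ for $\varpi$-almost every $\gamma$.
\end{itemize}

\begin{lemma}\label{lem:section}
Let $V$ be a finite-dimensional representation of $B$ on which $A$ is diagonalizable over $\R$. Let $v(b,h,y)\in V$ be a measurable function, defined over $\hat\nu$-almost every $(b,x)$, which is $B^\rho$-equivariant and invariant under the walk. Then $v$ is almost everywhere equal to a fixed $B$-invariant vector.
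\end{lemma}
\begin{proof}
Put $v(q):=v(b,f(q))$. By \eqref{eq:frame}, the weight components satisfy $v_\theta(T^nq)=e^{\theta(\sigma_n(q))}v_\theta(q)$. Since $T$ preserves $\PP$, (F1) and \eqref{eq:wild} force $v_\theta=0$ for $\theta\ne0$. So $v(q)$ is $A$-invariant and, by ergodicity, constant. By \eqref{eq:insert} it is fixed by $u(\gamma,q)$, and by (F3) it is fixed by $U$.
\end{proof}

\subsection{Tail measures}
Let $\tilde X:=\Omega\times\big(U^\rho\backslash(H\times Y)\big)$. The normalizer $\cl N$ of $U^\rho$ in $G$ acts on $\tilde X$ and commutes with the walk. The quotient of $\tilde X$ by $A^\rho$ is $\Omega\times X$. Let $\tilde\nu$ be the $A^\rho$-invariant Radon measure lifting $\hat\nu$, and put $p(q):=(b,U^\rho f(q))\in\tilde X$. This point does not depend on $\omega$.

The action of the letters is a homeomorphism $\supp\mu\times\tilde X\to\tilde X$ which sends $\mu\otimes\tilde\nu$ to $\tilde\nu$. Let $\tau:\tilde X\to\tilde X$ be the map which undoes the last letter, so $\tau(gp)=p$. We consider nonzero Radon measures on $\tilde X$ up to positive scalars, with the vague topology, and define
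\[
F(p):=\lim_{n\to\infty}\big[\mu^{*n}*\delta_{\tau^np}\big].
\]
To see that the limit exists, choose a continuous $\psi>0$ on $H/U$ with $\tilde\nu(\psi)=1$. The conditional measure of $\psi\tilde\nu$ given $\tau^n$ is proportional to $\psi\cdot(\mu^{*n}*\delta_{\tau^np})$. By the reverse martingale theorem, $F(p)$ exists almost everywhere, and $\psi F(p)$ is proportional to the conditional measure of $\psi\tilde\nu$ given the tail $\sigma$-algebra of $\tau$. Consequently:
\begin{itemize}
\item $\tilde\nu$ is an integral of the measures $F(p)$, suitably normalized;
\item $F(p')=F(p)$ for $F(p)$-almost every $p'$;
\item $F(p)$ has finite mass over compact subsets of $H/U$.
\end{itemize}
Directly from the definition, whenever $F(p)$ exists we have
\begin{equation}\label{eq:F}
F(dp)=dF(p)\quad(d\in\cl N),\qquad F(gp)=\mu*F(p)\quad(g\in\supp\mu).
\end{equation}
Let $\Sigma(p)\subseteq\cl N$ be the stabilizer of the class $F(p)$. It is a closed subgroup. Convolution by $\mu$ is injective on measures on $\tilde X$, so $\Sigma(gp)=\Sigma(p)$. Also $\Sigma(a^\rho p)=a^\rho\Sigma(p)(a^\rho)^{-1}$.

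\begin{definition}
The measure $\nu$ is \emph{reduced} if, for almost every $p$, the Lie algebra of $\Sigma(p)\cap S$ contains no nonzero $\operatorname{ad}$-nilpotent element of $\fr s$.
\end{definition}

We use Ratner's theorems \cite{Ra} in the following form; see also \cite[\S2]{MS}. Let $V\subseteq S$ be generated by $\Ad$-unipotent one-parameter subgroups. Every ergodic $V$-invariant probability measure on $S/\Delta$ is the invariant measure on a closed orbit $Ls\Delta$ of a closed connected group $L\supseteq V$. As $V$ and the measure vary, the groups $s^{-1}Ls$ range over a countable set.

\begin{proposition}\label{prop:notreduced}
Suppose that $\nu$ is not reduced. Then there are a nontrivial closed connected subgroup $L\subseteq S$ normalized by $\rho(B)$, and an orbit $Ly_0$ of finite volume, such that the fiber measures of $\nu$ are $L$-invariant and carried by $N_S(L)y_0$.
\end{proposition}
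\begin{proof}
Let $V(p)$ be generated by the $\Ad$-unipotent one-parameter subgroups of $\Sigma(p)\cap S$. It commutes with $\rho(U)$, and by ergodicity it is nontrivial almost everywhere. It preserves the projection of $F(p)$ to $\Omega\times H/U$, which is a Radon measure. So it preserves the measure $F(p)$ itself, and not only its class.

Disintegrate $F(p)$ over $\Omega\times H/U$, and then into $V(p)$-ergodic components. By Ratner's theorem, for almost every $(b,h,y)$ the closure of the $V$-orbit of $y$ is a finite-volume orbit of a connected group $L=L(b,h,y)$. The corresponding component is the invariant measure on that orbit.

Let $\pm v\in\bigwedge^{\dim L}\fr l$ be the volume element which gives the orbit volume one. Lemma~\ref{lem:section} applies to $v\otimes v$. Hence $L$ is almost everywhere constant and is normalized by $\rho(B)$, and the fiber measures are $L$-invariant.

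Finally, write $y=s\Delta$. The $\Delta$-conjugacy class of $s^{-1}Ls$ takes countably many values and is invariant under $B^\rho$ and the walk. It is therefore constant, which means that $y$ lies almost surely in a single $N_S(L)$-orbit.
\end{proof}

\section{Asymptotic pairs}

Let $\fr n^-:=\bigoplus_{\theta(\lambda)<0}\fr g_\theta$ and $N^-:=\exp\fr n^-$. The projection of $N^-$ to $H$ is $U^-$. In this section we construct pairs of points with the same future, with nearly independent pasts, and in relative position $N^-$. The construction adapts that of Rokhlin and Sinai, used for asymptotic pairs in \cite{BHR}.

\begin{proposition}\label{prop:pairs}
There is a probability measure $\JJ$ on triples $(q,q',z)\in\cl Z\times\cl Z\times N^-$ such that:
\begin{enumerate}
\item $q=(\omega,b,x)$ and $q'=(\omega',b',x')$ both have law $\PP$;
\item almost surely $\omega'=\omega$, and $zf(q)$ represents $x'$;
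\item $\JJ(q\in E,\ \xi(b')\in O)>0$ whenever $\PP(E)>0$ and $O$ is an open set meeting $\cl L$.
\end{enumerate}
\end{proposition}

For a partition $\cl P$ of $\cl Z$, write $\cl P_s^t:=\bigvee_{j=s}^tT^{-j}\cl P$. We denote entropy by $\mathsf H$. The next lemma is a form of Pinsker's formula.

\begin{lemma}\label{lem:pinsker}
Let $\cl G$ be a $\sigma$-algebra with $T^{-1}\cl G\subseteq\cl G$, and let $\cl P$ be a partition of finite entropy. If $\cl R$ is a finite $T^r\cl G$-measurable partition, where $r\geq1$, then $\mathsf H(\cl R\mid\cl G\vee\cl P_t^\infty)\to\mathsf H(\cl R\mid\cl G)$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Consider the conditional mutual information
\[
I(r,t):=\lim_{N\to\infty}\big(\mathsf H(\cl P_t^N\mid\cl G)-\mathsf H(\cl P_t^N\mid T^r\cl G)\big).
\]
It is nonincreasing in $t$, and it bounds the difference of the two entropies in the statement. Telescoping gives $I(nr,0)=\sum_{j<n}I(r,jr)$. So it suffices to show that $I(n,0)=o(n)$.

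The numbers $e_i:=\mathsf H(\cl P\mid\cl P_{-i}^{-1}\vee T^i\cl G)$ decrease to a limit $e_\infty$. By the chain rule, $\mathsf H(\cl P_0^N\mid\cl G)=\sum_{i\le N}e_i$ and $\mathsf H(\cl P_0^N\mid T^n\cl G)\ge\sum_{i\le N}e_{i+n}$. Hence $I(n,0)\le\sum_{i<n}(e_i-e_\infty)=o(n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
We first choose partitions, following Ma\~n\'e \cite{Ma}. Fix $C$ with $\|\Ad a_1(q)^\rho\|\le e^C$ for all $q$. Fix a set $E_0$ of positive measure on which $f$ is bounded, and let $R$ be the return time to $E_0$. Let $\e_1$ be small and let $\e_i\downarrow0$. The partition $\cl P^{(i)}$ has $\cl Z\smallsetminus E_0$ as one atom. It cuts $E_0\cap\{R=j\}$ into $O_i(e^{O(j)})$ pieces, on each of which the values of $f$ have diameter at most $\e_ie^{-Cj}$. Since $R$ is integrable, $\cl P^{(i)}$ has finite entropy.

Let $\cl R$ be an event depending on finitely many letters of $b$, and let $\e>0$. The event $\cl R$ is independent of the $\sigma$-algebra $\cl G_0$ generated by $\omega$. Apply Lemma~\ref{lem:pinsker} successively to $\cl G_i:=\cl G_{i-1}\vee(\cl P^{(i)})_{t_i}^\infty$, with $t_i$ large. We obtain $\cl F:=\bigvee_i\cl G_i$ such that conditioning on $\cl F$ lowers the entropy of $\cl R$ as little as we wish. So we may assume that $\|\PP(\cl R\mid\cl F)-\PP(\cl R)\|_1\le\e$. Let $(q,q')$ be conditionally independent given $\cl F$. Then (1) holds, $\omega=\omega'$, and
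\begin{equation}\label{eq:indep}
\JJ(q\in E,\ q'\in\cl R)\ge\PP(E)\PP(\cl R)-\e\qquad\text{for all }E.
\end{equation}

At each visit $n\ge t_i$ of $q$ to $E_0$, the frames of $T^nq$ and $T^nq'$ are within $\e_ie^{-CR}$ of each other. Their $H$-components define the same point of $H/P^-$. So there is a unique small $\sy_n\in\fr u^-\oplus\fr m\oplus\fr s$ such that $\exp(\sy_n)f(T^nq)$ represents the $X$-coordinate of $T^nq'$, and $\|\sy_n\|\ll\e_ie^{-CR}$.

By \eqref{eq:frame}, this relative position is transported by conjugation by $A^\rho$. It stays $O(\e_i)$ until the next visit, where by uniqueness it equals the new $\sy_n$. Transporting back to time $0$, we find $\sy$ such that $\exp(\sy)f(q)$ represents $x'$ and $\Ad(a_n(q)^\rho)\sy\to0$. Thus $\theta(\sigma_n(q))\to-\infty$ for every weight $\theta$ occurring in $\sy$. By \eqref{eq:wild}, $\sy\in\fr n^-$ almost surely. This proves (2), with $z=\exp\sy$.

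For $O$ in a countable base and $j\ge1$, carry out this construction with $\e=1/j$ and with $\cl R$ approximating $\{\xi(b)\in O\}$ to within $1/j$. By \eqref{eq:indep}, a convex combination of all these measures with positive weights satisfies (3).
\end{proof}

\section{The drift}

\subsection{Linearization}
Let $\fr c$ be the center of $\fr s$. The group $\Ad U^\rho$ is a unipotent algebraic subgroup of $\GL(\fr g)$. By Chevalley's theorem, it is the stabilizer of a vector in a rational representation of $\GL(\fr g)$. Split this vector into $A^\rho$-eigenvectors, each of which is $U^\rho$-invariant, and place them in separate copies of the representation. We obtain a representation $W$ of $G$ and a vector $w_0\in W$ whose stabilizer has Lie algebra $\fr u^\rho\oplus\fr c$.

Twist the action of $B^\rho$ on each copy by the inverse of the corresponding eigencharacter. This gives an action $*$ of $B$ on $W$ with
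\[
\beta*w_0=w_0,\qquad \beta*(gw)=\beta^\rho g(\beta^\rho)^{-1}(\beta*w),\qquad u*w=u^\rho w\quad(u\in U).
\]
Weights on $W$ will refer to $*$. Let $\pi_\theta$ be the projection onto the weight space $W_\theta$, and choose a norm for which the weight spaces are orthogonal. Define
\[
W_0:=\{w\in W:\ u*w\text{ has only tame weights, for every }u\in U\}.
\]
This is the largest $B$-invariant subspace with tame weights, and it contains $w_0$. The goal of this section is the following statement.

\begin{proposition}\label{prop:drift}
If $\nu$ is reduced, then $z^{-1}w_0\in W_0$ for $\JJ$-almost every $(q,q',z)$.
\end{proposition}

\subsection{Four points}
A \emph{configuration} consists of a typical triple $(q,q',z)$, a word $\gamma$, and integers $\ell,n\ge0$. We set
\[
q_1:=T^\ell q,\qquad q_2:=T^n(\gamma q_1),\qquad q_3:=T^nq_1,
\]
and define $q_1',q_2',q_3'$ in the same way. Put $z_j:=a_j(q)^\rho z(a_j(q)^\rho)^{-1}$ and
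\[
a:=a_n(q_1),\qquad u:=u(\gamma,q_1),\qquad \delta:=(au)^\rho z_\ell((au)^\rho)^{-1}.
\]
Let $f_2:=(au)^\rho\,g_{\ell+n-1}\cdots g_\ell\,\gamma f(q_1)$. Then $f_2$ represents the $X$-coordinate of $q_2$, and $\delta f_2$ represents that of $q_2'$. By \eqref{eq:frame} and \eqref{eq:insert}, $f_2=e^\rho f(q_2)$ for some $e\in A$. By (F2), $e$ is bounded in $n$. So the quantity
\[
D(\gamma,q_1):=\operatorname{length}(\gamma)+\|\log u\|+\sup_n\|\log e\|
\]
is finite almost surely.

\begin{lemma}\label{lem:four}
Let $\cl K\subseteq\cl Z$ be a compact set on which $f$ and $F\circ p$ are continuous. Consider a sequence of configurations with $n\to\infty$, $D(\gamma,q_1)\le D_0$, $z_{\ell+n}\to1$ and $q_2,q_2',q_3,q_3'\in\cl K$. Suppose that $\delta\in U^\rho\delta'$, where $\delta'\to d\in\cl N$. Then $d\in\Sigma(e^\rho p(q_\infty))$ for some $q_\infty\in\cl K$ and some $e\in A$ with $\|\log e\|\le D_0$.
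\end{lemma}
\begin{proof}
Let $p_2,p_2',p_3,p_3'\in\tilde X$ be the points which have the pasts of $q_2,q_2',q_3,q_3'$ and are represented by
\[
f_2,\qquad \delta f_2,\qquad f(q_3),\qquad z_{\ell+n}f(q_3).
\]
The point $p_3$ is obtained from $p(q)$ by applying $\ell+n$ letters and then $a_{\ell+n}(q)^\rho$. The point $p_2$ is obtained in the same way, with $\gamma$ inserted among the letters. The same holds for $p_3'$ and $p_2'$, starting from $(b',U^\rho zf(q))$. If $\gamma$ has length $r$, then \eqref{eq:F} gives
\[
F(p_2)=\mu^{*r}*F(p_3),\qquad F(p_2')=\mu^{*r}*F(p_3').
\]
The primed and unprimed pasts agree in their first $n$ letters. Along a subsequence, $r$ is constant, $p_3$ and $p_3'$ have a common limit, $p_2\to p_\infty=e^\rho p(q_\infty)$, and $p_2'\to dp_\infty$. All these points lie in the closed set $A^\rho p(\cl K)$, on which $F$ is continuous. Therefore $F(p_\infty)=F(dp_\infty)=dF(p_\infty)$.
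\end{proof}

\subsection{Proving Proposition~\ref{prop:drift}}
Let $\zeta:=z^{-1}w_0-w_0$. Every weight $\theta$ of $\zeta$ satisfies $\theta(\lambda)<0$. Consider the polynomial maps $\cl Q_{\theta,\theta'}(u):=\pi_{\theta'}(u*\pi_\theta\zeta)$ from $U$ to $W$. For any configuration,
\begin{equation}\label{eq:Q}
\delta^{-1}w_0-w_0=\cl Q(u),\qquad\text{where}\quad \cl Q:=\sum_{\theta,\theta'}e^{\theta(\sigma_\ell(q))+\theta'(\sigma_n(q_1))}\cl Q_{\theta,\theta'}.
\end{equation}
The map $\cl Q_{\theta,\theta'}$ takes values in $W_{\theta'}$ and is homogeneous of weight $\theta'-\theta$ under conjugation by $A$. So the summands lie in independent subspaces of a fixed finite-dimensional space of polynomial maps. We norm that space by the maximum of the norms of the components, and write $\Phi(\ell,n):=\|\cl Q\|$.

Suppose that the proposition fails. By (F1) and (F2), there are a weight $\theta_1$ which is not tame, a number $R\ge1$, and an event $E$ with $\JJ(E)>0$ on which the following hold.
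\begin{itemize}
\item[(a)] Some $\cl Q_{\theta,\theta_1}$ is nonzero. Every nonzero $\cl Q_{\theta,\theta'}$ has norm in $[e^{-R},e^R]$, and $\|\log z\|\le R$.
\item[(b)] $\|\sigma_j(q)-\sigma_j(q')\|\le R$ for all $j\ge0$.
\item[(c)] $\theta(\sigma_j(q))\le R-j/R$ for all $j\ge0$ and all weights $\theta$ of $W$ or $\fr g$ with $\theta(\lambda)<0$.
\end{itemize}
Let $\e\in(0,1)$, to be chosen in Step 4. No constant below depends on $\e$. Let $N$ be large in terms of $\e$.

\medskip\noindent\emph{Step 1: the choice of times.}
Choose independently $(q,q',z)$ with law $\JJ$, a word $\gamma$ with law $\varpi$, and a uniform integer $t\in(N,2N]$. Let $\cl E$ be the event that $E$ holds and $\theta_1(\sigma_t(q))\ge t^{1/4}$. By \eqref{eq:wild}, it has probability at least $\JJ(E)/3$. On $\cl E$,
\[
\Phi(0,t)\ge e^{t^{1/4}-R},\qquad\Phi(t,0)\le e^{2R-t/R}.
\]
Let $\ell$ be the least integer with $\Phi(\ell,t-\ell)\le\e$, and put $n:=t-\ell$. These times do not depend on $\gamma$. Since $\sigma$ has bounded increments, there is a constant $C_0$ with
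\begin{equation}\label{eq:size}
\e/C_0\le\Phi(\ell,n)\le\e,
\end{equation}
and $\ell,n\to\infty$ uniformly as $N\to\infty$.

\medskip\noindent\emph{Step 2: the points are not concentrated on small sets.}
We claim that there is $C_1$ such that, for any sequence of sets $\cl B_j$ of pairs (word, point),
\begin{equation}\label{eq:dom}
\operatorname{Prob}\big(\cl E,\ (\gamma,q_1)\in\cl B_n\big)\le C_1\sup_j(\varpi\otimes\PP)(\cl B_j),
\end{equation}
and the same bound holds for $q_1'$.

By (a), (b), (c) and \eqref{eq:size}, there is a constant $R'$ such that both $q_1$ and $q_1'$ belong to the following set $D_{\ell,n}$. It consists of the points $q_*$ for which there are weights $\theta,\theta'$ of $W$ with
\[
\theta(\sigma_j(T^{-\ell}q_*))\le R'-j/R\quad(\forall j\ge0),\qquad
\big|\theta(\sigma_\ell(T^{-\ell}q_*))+\theta'(\sigma_n(q_*))-\log\e\big|\le R'.
\]
Fix $n$ and $q_*$. Suppose that this holds for $\ell<\ell'$, with the same $\theta,\theta'$. Subtracting gives $\theta(\sigma_{\ell'-\ell}(T^{-\ell'}q_*))\ge-2R'$, so $\ell'-\ell\le3RR'$. Hence $\sum_\ell\mathbf 1_{D_{\ell,n}}$ is bounded by a constant.

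For each fixed $\ell$, the points $T^\ell q$ and $T^\ell q'$ have law $\PP$. So the left side of \eqref{eq:dom} is at most
\[
\frac1N\sum_{n\le2N}\sum_\ell(\varpi\otimes\PP)\{(\gamma,q_*)\in\cl B_n:\ q_*\in D_{\ell,n}\},
\]
and the claim follows. In particular, on $\cl E$, the laws of $q_i$ and $q_i'$ are at most $C_1\PP$ for $i=1,2,3$.

\medskip\noindent\emph{Step 3: good configurations.}
By (F3) and compactness of the unit sphere of polynomials, almost every $q_*$ has the following property for some $c>0$: for every polynomial map $\cl Q$ in our space,
\[
\varpi\{\gamma:\ \|\cl Q(u(\gamma,q_*))\|\ge c\|\cl Q\|\}\ge c.
\]
Fix $c$ which works outside a set of measure $\JJ(E)/(6C_1)$. By \eqref{eq:dom}, with probability at least $c\JJ(E)/6$ the event $\cl E$ holds and
\begin{equation}\label{eq:lower}
\|\cl Q(u)\|\ge c\e/C_0.
\end{equation}

Next choose $D_0$, a compact set $\cl K$ and $\e_0>0$ such that $\{D>D_0\}$ and $\cl Z\smallsetminus\cl K$ have measure less than $c\JJ(E)/(100C_1)$, and such that:
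\begin{itemize}
\item $f$ and $F\circ p$ are continuous on $\cl K$, and $\sigma_j/j\to\lambda$ uniformly on $\cl K$;
\item if $q_*\in\cl K$ and $\|\log e\|\le D_0$, then $\Sigma(e^\rho p(q_*))$ contains no element $\exp\sy$ with $\sy\in\fr s$ $\operatorname{ad}$-nilpotent and $0<\|\sy\|\le\e_0$.
\end{itemize}
The last condition can be met because $\nu$ is reduced, and because a sufficiently small element of a closed subgroup has its logarithm in the Lie algebra of that subgroup.

By \eqref{eq:dom}, for each large $N$ there is a configuration in $\cl E$ which satisfies \eqref{eq:lower}, has $D(\gamma,q_1)\le D_0$, and has $q_1,q_2,q_2',q_3,q_3'\in\cl K$. We let $N\to\infty$ along these configurations, passing to subsequences freely.

\medskip\noindent\emph{Step 4: the limit.}
By (a) and (c), $z_\ell\to1$ and $z_{\ell+n}\to1$. Let $\fr d$ be an $A^\rho$-invariant complement to $\fr c$ in $\fr p^-\oplus\fr s$, so that $\fr g=\fr d\oplus\fr c\oplus\fr u^\rho$. Since $u$ is bounded, we can write
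\[
u^\rho z_\ell^{-1}(u^\rho)^{-1}\in\exp(\sy_N+\mathsf c_N)U^\rho,\qquad \sy_N\in\fr d,\quad\mathsf c_N\in\fr c,\quad \sy_N,\mathsf c_N\to0.
\]
Put $\Psi(\sy):=\exp(\sy)w_0-w_0$ and $\sy_N':=\Ad(a^\rho)\sy_N$. Then
\[
\delta\in U^\rho\exp(-\sy_N'-\mathsf c_N),\qquad\cl Q(u)=\Psi(\sy_N').
\]
The map $\Psi$ is $A$-equivariant, and $\|\Psi(\sy)\|\asymp\|\sy\|$ on a fixed ball in $\fr d$. The function $s\mapsto\|a^s*\Psi(\sy_N)\|$ is convex, and it is $O(\e)$ at $s=0$ and $s=1$. So for small $\e$, the path $\Ad(a^s)^\rho\,\sy_N$, $0\le s\le1$, cannot leave that ball. By \eqref{eq:size} and \eqref{eq:lower}, $\|\sy_N'\|\asymp\e$. We now fix $\e$ so small that $\|\sy_N'\|\le\e_0$, and let $\sy\ne0$ be a limit of $\sy_N'$.

We may assume that $\theta(\log a)$ converges in $[-\infty,\infty]$ for each weight $\theta$ of $\fr g$. Let $\fr g^\infty$ be the sum of the $\fr g_\theta$ for which the limit is $+\infty$. This is a subalgebra of $\operatorname{ad}$-nilpotent elements. It meets $\fr c$ trivially, and it contains $\fr u^\rho$ because $q_1\in\cl K$. Since $\sy_N\to0$, we have $\sy\in\fr g^\infty\cap\fr d\subseteq\fr s$.

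Let $\sx$ belong to the root space of a positive root $\alpha$. Then
\[
\sx^\rho\,\cl Q(u)=e^{-\alpha(\log a)}\,\frac{d}{ds}\Big|_{s=0}\cl Q(\exp(s\sx)u)\longrightarrow0.
\]
So $\fr u^\rho$ annihilates $\exp(\sy)w_0$, and therefore
\[
\Ad(\exp(-\sy))\fr u^\rho\subseteq(\fr u^\rho\oplus\fr c)\cap\fr g^\infty=\fr u^\rho.
\]
Thus $d:=\exp(-\sy)$ lies in $\cl N$. By Lemma~\ref{lem:four}, $d\in\Sigma(e^\rho p(q_\infty))$ with $q_\infty\in\cl K$ and $\|\log e\|\le D_0$. This contradicts the choice of $\e_0$.\qed

\section{The reduced case}\label{sec:reduced}

For a homomorphism $\phi:H\to S$, write $g^\phi:=(g,\phi(g))$, and use the same notation for Lie algebras.

\begin{proposition}\label{prop:reduced}
Suppose that $\nu$ is reduced. Then there are homomorphisms $\phi:H\to S$ and $\chi:A\to S$, with commuting images and with $\rho(au)=\chi(a)\phi(au)$, such that $\nu$ is invariant under $\chi(A)$ and $(M^\circ)^\phi$.
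\end{proposition}

Note that $\chi(A)$ and $M^\phi$ normalize $B^\rho$. So they act on $X$, and they commute with the walk.

\subsection{Extending $\rho$}
Define
\[
\fr z:=\{\sy\in\fr g:\ \sy w_0\in W_0\}.
\]
This space is $B^\rho$-invariant and contains $\fr b^\rho$. The map $\sy\mapsto\sy w_0$ preserves weights and has kernel $\fr u^\rho\oplus\fr c$. Hence
\begin{equation}\label{eq:z}
\fr z=\fr u^\rho\oplus\bigoplus_{\theta\text{ tame}}(\fr z\cap\fr g_\theta).
\end{equation}
It follows that the span of $\fr zW_0$ has tame weights. It is also $B$-invariant, so $\fr zW_0\subseteq W_0$. In particular, $\fr z$ is a subalgebra.

\begin{lemma}\label{lem:inz}
Almost surely, $z\in\exp(\fr z\cap\fr n^-)$.
\end{lemma}
\begin{proof}
Write $z^{-1}=z_*\exp\sy$, with $z_*\in\exp(\fr z\cap\fr n^-)$ and with $\sy$ in an $A^\rho$-invariant complement to $\fr z\cap\fr n^-$ in $\fr n^-$. This is possible near the identity, and hence everywhere, since $\exp(\lambda)^\rho$ contracts $N^-$. By Proposition~\ref{prop:drift}, $\exp(\sy)w_0\in W_0$. Suppose that $\sy\ne0$, and let $\sy_\theta$ be a nonzero weight component with $\theta(\lambda)$ maximal. Then $\sy_\theta w_0=\pi_\theta(\exp(\sy)w_0)\in W_0$. So $\sy_\theta\in\fr z$, a contradiction.
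\end{proof}

\begin{lemma}
The projection $\fr h_1$ of $\fr z$ to $\fr h$ is all of $\fr h$.
\end{lemma}
\begin{proof}
Let $v\in U^-$ be the $H$-component of $z$, and let $h=h(q)$. Then $\xi(b)=hP$ and $\xi(b')=hv^{-1}P$. By Proposition~\ref{prop:pairs}(3), these two flags are opposite with positive probability. In that case $\Ad(v)\fr u\cap\fr p=0$.

Since $\fr h_1\supseteq\fr b$, its orthogonal complement $\fr h_1^\perp$ for the Killing form is an $\fr h_1$-submodule of $\fr m\oplus\fr u$. By Lemma~\ref{lem:inz} it is $\Ad(v)$-invariant, so $\fr h_1^\perp\cap\fr u=0$. Being $\fr b$-invariant, it then lies in $\fr m$ and centralizes $\fr b$. As $H$ has no compact factors, $\fr h_1^\perp=0$.
\end{proof}

By Mostow's theorem \cite{Mo}, the diagonalizable group $\Ad A^\rho$ preserves a Levi subalgebra of $\fr z$. An ideal of this Levi subalgebra projects isomorphically onto $\fr h$, so it is the graph $\fr h^\phi$ of a homomorphism $\phi:H\to S$. Positive roots are not tame, so \eqref{eq:z} shows that $\phi=\rho$ on $U$. Since $A^\rho$ normalizes the graph, $\chi(a):=\phi(a)^{-1}\rho(a)$ centralizes $\phi(H)$. It follows that $\chi$ is a homomorphism, and that $\Ad\chi(A)$ is diagonalizable over $\R$.

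We have $\fr z=\fr h^\phi\oplus\fr e$, where $\fr e:=\fr z\cap\fr s$ has tame weights. Decompose $\fr e$ into weight spaces for $\chi(A)$. Each of them is a $\phi(H)$-module. Consider one with $\chi$-weight $\theta$ satisfying $\theta(\lambda)\ge0$, and let $\theta'$ be a highest weight of $\phi(H)$ in it. Then $\theta'(\lambda)\geq0$ and $\theta+\theta'$ is tame, which forces $\theta=\theta'=0$. So this weight space lies in $\fr g_0$.

Let $\fr e_1$ be the sum of the remaining weight spaces, those with $\theta(\lambda)<0$. The group $E_1:=\exp\fr e_1$ is simply connected and nilpotent, and it is normalized by $\phi(H)$ and $\chi(A)$. By Lemma~\ref{lem:inz},
\begin{equation}\label{eq:zform}
z\in(U^-)^\phi E_1\quad\text{almost surely}.
\end{equation}

Put $N^0:=\exp(\fr e_1\cap\fr g_0)$, so that $E_1=N^0(E_1\cap N^-)$. Since $\fr e$ has tame weights, $N^0$ centralizes $U^\rho$. Thus the weights of $\phi(A)$ on $\fr n^0$ are dominant. They are nonzero, being opposite to the $\chi$-weights. Therefore
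\begin{equation}\label{eq:expand}
\text{conjugation by }(ma)^\phi\text{ expands }N^0\qquad(m\in M,\ a\in\exp\fr a^{++}).
\end{equation}
The group $\cl N_0:=(MA)^\phi\ltimes N^0$ lies in $\cl N$ and centralizes $A^\rho$. By ergodicity, $\Sigma(p)\cap\cl N_0$ is almost everywhere equal to a fixed closed subgroup $\Sigma_0$. Let $\bar\Sigma$ be the closure of its projection to $MA$.

\subsection{Cross-ratios}
We show that $\bar\Sigma$ is large. Results of this type on non-arithmeticity are due to Benoist \cite{Be2} and Guivarc'h and Raugi \cite{GR}; see also \cite{GQX}. We give a direct argument for the form we need.

\begin{lemma}\label{lem:analytic}
Let $O\subseteq H/P$ be a connected open set meeting $\cl L$. A real analytic function on $O$ which vanishes on $O\cap\cl L$ is zero. The same holds for $\cl L^-\subseteq H/P^-$.
\end{lemma}
\begin{proof}
By \cite{Be1}, some loxodromic $g\in\Gamma$ has its attracting fixed point in $O$. Identify its basin of attraction with $\fr u^-$ in such a way that $g$ acts as $\Ad(ma)$, with $m\in M$ and $a\in\exp\fr a^{++}$. Suppose that the function $\varphi$ is not zero. Split its Taylor series into eigenfunctions of $\Ad(a)$, and let $\varphi_0$ be the nonzero part with the largest eigenvalue $s$. It is a polynomial.

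Choose $j\to\infty$ with $m^j\to1$. For $x\in\cl L$ in the basin, we get $\varphi_0(x)=\lim s^{-j}\varphi(g^jx)=0$. This contradicts the Zariski density of $\cl L$.
\end{proof}

\begin{lemma}\label{lem:cross}
The group $\bar\Sigma$ contains $M^\circ A$.
\end{lemma}
\begin{proof}
For $u\in U$ and $v\in U^-$, define $c(u,v)\in MA$ by $vu^{-1}\in Uc(u,v)U^-$, whenever this is possible. Take a typical $(q,q',z,\gamma)$. Let $u=u(\gamma,q)$, and let $v$ be the $H$-component of $z$. Then $c=c(u,v)$ is defined, because $\gamma\xi(b')$ is transverse to $\eta(\omega)$. By \eqref{eq:zform},
\[
u^\rho z(u^\rho)^{-1}\in U^\rho c^\phi N^0N^-.
\]
So, for the configurations with $\ell=0$ and $n\to\infty$, the element $\delta$ converges modulo $U^\rho$ to some $d\in c^\phi N^0$.

Let $\cl K$ be as in Lemma~\ref{lem:four}, with measure at least $1-\e$ and with $\Sigma(p(q_*))\cap\cl N_0=\Sigma_0$ for $q_*\in\cl K$. With probability at least $1-4\e$, the points $q_2,q_2',q_3,q_3'$ all lie in $\cl K$ for infinitely many $n$. Lemma~\ref{lem:four} then gives $d\in\Sigma_0$. Hence $c(u,v)\in\bar\Sigma$ almost surely.

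Now $u$ and $v$ are determined by $h=h(q)$, $\gamma$ and $\xi'=\xi(b')$, through the equations
\[
hu^{-1}P^-=\gamma^{-1}hP^-,\qquad hv^{-1}P=\xi'.
\]
Fix $h$ in the support of the law of $h(q)$, so that $hP\in\cl L$ and $hP^-\in\cl L^-$. By Proposition~\ref{prop:pairs}(3) and continuity, $c(u,v)\in\bar\Sigma$ for all $\xi'\in\cl L$ and $\gamma\in\Gamma$ for which it is defined. The closure of $\Gamma^{-1}hP^-$ contains $\cl L^-$. So $\log c(u,v)\in\operatorname{Lie}\bar\Sigma$ for all small $u,v$ with $hu^{-1}P^-\in\cl L^-$ and $hv^{-1}P\in\cl L$.

Applying Lemma~\ref{lem:analytic} in each variable, we get $\log c(u,v)\in\operatorname{Lie}\bar\Sigma$ for all small $u,v$. The mixed second derivative at the identity shows that $\operatorname{Lie}\bar\Sigma$ contains the projection of $[\fr u,\fr u^-]$ to $\fr m\oplus\fr a$. This projection is onto, since $H$ has no compact factors.
\end{proof}

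\begin{proof}[Proof of Proposition~\ref{prop:reduced}]
By Lemma~\ref{lem:cross}, some $d_0\in\Sigma_0$ projects to an element $m_0a_0$ with $a_0\in\exp\fr a^{++}$. By \eqref{eq:expand}, $d_0^{-1}$ acts as a contraction on $\cl N_0/(MA)^\phi\cong N^0$, and so it has a fixed point. Conjugate $\phi$ and $\chi$ by the corresponding element of $N^0$. This element centralizes $\rho(B)$, so the identity $\rho(au)=\chi(a)\phi(au)$ is preserved, and now $d_0=(m_0a_0)^\phi$.

Let $d\in\Sigma_0\cap g^\phi N^0$. Along a sequence $j\to\infty$ with $m_0^j\to1$, we have $d_0^{-j}dd_0^j\to g^\phi$. Hence $\Sigma_0\supseteq\bar\Sigma^\phi\supseteq(M^\circ A)^\phi$.

So each $g^\phi$ with $g\in M^\circ A$ multiplies the measure $F(p)$ by a positive scalar. By \eqref{eq:F}, this scalar is invariant under $A^\rho$ and the walk. By ergodicity it is a constant $\kappa(g)$, and therefore $g^\phi\tilde\nu=\kappa(g)\tilde\nu$. The character $\kappa$ is trivial on the compact group $M^\circ$. For $a\in A$, the element $\chi(a)=a^\rho(a^\phi)^{-1}\in S$ multiplies $\tilde\nu$ by $\kappa(a)^{-1}$. It also preserves the projection of $\tilde\nu$ to $H/U$, which is a Radon measure. So $\kappa(a)=1$.
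\end{proof}

\section{Proving the main results}

\subsection{The classification}
We use the theorem of Benoist and Quint \cite{BQ2} in the following form. Let $\Delta$ be a lattice in a Lie group $S$, and let $\mu'$ be a compactly supported probability measure on $S$. Suppose that the Zariski closure of the semigroup generated by $\Ad(\supp\mu')$ is Zariski connected and semisimple without compact factors. Then every $\mu'$-stationary probability measure on $S/\Delta$ is invariant under $\supp\mu'$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $L,\phi,\chi$ as in Definition~\ref{def:standard}, use the coordinates $(k,y)\mapsto[k,\phi(k)^{-1}y]$ on $X$. If $gk=k'au$ is the Iwasawa decomposition, then modulo $L$ we have
\begin{equation}\label{eq:flat}
g(k,y)=(k',\chi(a)\phi(g)y),\qquad m^\phi(k,y)=(km^{-1},y)\quad(m\in M).
\end{equation}
In these coordinates a standard measure is $\bar\nu\otimes\sm$, so it is stationary.

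Conversely, let $\nu$ be ergodic and stationary. Consider the closed connected subgroups $L$ which satisfy the conclusion of Proposition~\ref{prop:notreduced}, allowing also the trivial group. Choose one of maximal dimension, with its point $y_0$.

Put $S':=N_S(L)/L$. Since $Ly_0$ is closed, the stabilizer of $y_0$ in $N_S(L)$ has discrete image $\Delta'$ in $S'$. The space $Y':=S'/\Delta'$ parametrizes the $L$-orbits in $N_S(L)y_0$, and these orbits have finite volume. So probability measures on $Y'$ correspond bijectively to $L$-invariant probability measures on $N_S(L)y_0$. In this way $\nu$ corresponds to an ergodic stationary measure $\nu'$ on the bundle with fiber $Y'$.

The measure $\nu'$ is reduced. Otherwise, the preimage in $N_S(L)$ of the group given by Proposition~\ref{prop:notreduced} would contradict the maximality of $L$. Proposition~\ref{prop:reduced} now gives $\phi$ and $\chi$ with values in $S'$, and shows that the fiber measures are $\chi(A)$-invariant. By Levi's theorem, $\phi$ lifts to $N_S(L)$.

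Let $\nu''$ be the average of $\nu'$ over $M^\phi$. It is stationary, and $\nu'\le[M:M^\circ]\nu''$. Its limit measures $\nu_b''$ are invariant under $M^\phi$ and $\chi(A)$, since these groups commute with the walk. In the coordinates \eqref{eq:flat}, $\nu_b''$ is therefore the product of two measures: the $M$-invariant probability on the fiber of $K\to H/P$ over $\xi(b)$, and a $\chi(A)$-invariant probability $\sm_b$ on $Y'$.

View $\sm_b$ as an $L$-invariant measure on $Y$. By \eqref{eq:flat}, $\sm_{gb}=\phi(g)\sm_b$. So $\sm:=\int\sm_b\,db$ is $\phi_*\mu$-stationary, and $\sm_b=\lim\phi(b_1\cdots b_n)\sm$. By the theorem of Benoist and Quint, $\sm$ is $\phi(\Gamma)$-invariant. Hence $\sm_b=\sm$ almost surely, and $\nu''$ corresponds to $\nu_{L,\phi,\sm}$.
\end{proof}

\subsection{The case of $k$-lattices}
\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
We pass to the simply connected cover of $H$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\lambda$ on $\R^n$. For the groups in the statement, $\lambda_1>\lambda_2$. Moreover, a $B$-invariant subspace which meets a weight space of $A$ contains all the weight spaces with larger eigenvalue. Hence the $B$-invariant $i$-planes form a single $M$-orbit, and $\lambda$ has trace $\lambda_1+\dots+\lambda_i$ on each of them.

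By \cite[Theorem~1.7]{BQproj}, the ergodic stationary measures on the projective space of a representation correspond bijectively to the compact orbits. Every compact orbit contains a $B$-fixed point. So each $\Gr_i(\R^n)$ has a unique stationary measure, which lives on the orbit of a $B$-invariant plane.

\medskip\noindent\emph{Uniqueness.}
Let $V$ be a $B$-invariant $k$-plane. Every stationary measure on $X_{k,n}$ is the image of one on the bundle $X$ given by $S=\PGL(V)$, $\Delta\cong\PGL_k(\Z)$ and $\rho(\beta)=\beta|_V$. The algebra $\fr h$ is simple and has no nontrivial real representation of dimension less than $n$; this is where $\SO(2,1)$ and $\SO(3,2)$ are excluded. By Corollary~\ref{cor:stiff}, the fiber measures are $\rho(B)$-invariant.

The plane $V$ contains the highest weight line $\R e_1$ and lies in the $B$-invariant hyperplane. The group $A$ contains the elements $\operatorname{diag}(e^t,1,\dots,1,e^{-t})$, which act on $V$ as $\operatorname{diag}(e^t,1,\dots,1)$. The group $U$ induces on $V$ all the maps $v\mapsto v+\varphi(v)e_1$ with $\varphi\in(V/\R e_1)^*$. So $\rho(B)$ contains a one-parameter diagonal subgroup together with its expanding horospherical subgroup. Expanding translates of horospheres equidistribute in $Y$, by mixing \cite{EMc}. Hence the only $\rho(B)$-invariant probability measure on $Y$ is the Haar measure. The natural lift is stationary, so (1) follows.

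For pairs, $S=\PGL_k(\R)\times\PGL_{n-k}(\R)$, and Corollary~\ref{cor:stiff} applies for the same reason. Again $\rho(B)$ contains a one-parameter diagonal subgroup, nontrivial in each nontrivial factor, together with its expanding horospherical subgroup. For $\SL_n(\R)$ this is clear, and for $\SO(n-1,1)^\circ$ it is the computation in \cite[\S4.2]{BS}.

\medskip\noindent\emph{Non-escape of mass.}
We adapt the height function of Eskin and Margulis \cite{EMa}. For a primitive subgroup $\Lambda'\subseteq\Lambda$ of rank $i$, put
\[
d(\Lambda'):=\operatorname{covol}(\Lambda')/\operatorname{covol}(\Lambda)^{i/k},\qquad\alpha_i(\Lambda):=\max_{\operatorname{rank}\Lambda'=i}d(\Lambda')^{-1}.
\]
Then $\alpha_0=\alpha_k=1$. By uniqueness of the stationary measures on the Grassmannians, for $0<i<k$ we have, uniformly in $\Lambda'\subseteq\Lambda$,
\[
\frac1N\int\log\frac{d(g\Lambda')}{d(\Lambda')}\,d\mu^{*N}(g)\longrightarrow(\lambda_1+\dots+\lambda_i)-\frac ik(\lambda_1+\dots+\lambda_k)>0.
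\]
So there are $N$, $s>0$ and $c<1$ such that $\int d(g\Lambda')^{-s}d\mu^{*N}(g)\le c\,d(\Lambda')^{-s}$. Let $\cl A$ be the averaging operator of $\mu^{*N}$. Let $\kappa$ bound the ratios $(d(g\Lambda')/d(\Lambda'))^{\pm1}$ for $g\in\supp\mu^{*N}$.

If only one primitive $\Lambda'$ of rank $i$ has $d(\Lambda')^{-1}\ge\kappa^{-2}\alpha_i$, then $\cl A\alpha_i^s\le c\alpha_i^s$ at $\Lambda$. Otherwise, the inequality $d(\Lambda'\cap\Lambda'')\,d(\Lambda'+\Lambda'')\le d(\Lambda')d(\Lambda'')$ gives $\cl A\alpha_i^s\le\kappa^{2s}(\alpha_{i-j}\alpha_{i+j})^{s/2}$ for some $j\ge1$. Hence the function $\mathsf h:=\sum_{i=0}^k\e^{i(k-i)}\alpha_i^s$ satisfies
\[
\cl A\mathsf h\le(c+k\e\kappa^{2s})\,\mathsf h+2.
\]
For small $\e$ the coefficient is less than one, and $\mathsf h$ is proper by Mahler's criterion.

By \cite[\S3]{BQ3}, such an inequality implies that, from every starting point, the empirical measures of almost every trajectory are tight. For pairs, apply this to each of the two lattices. By Breiman's law of large numbers, also recalled in \cite[\S3]{BQ3}, almost surely every limit of the empirical measures is stationary. By (1), it equals $\nu$. This proves (2).
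\end{proof}

\end{document}
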